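\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mic}{Mic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
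\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title[The Ratios Conjecture for a Prime Modulus]{The Ratios Conjecture for Dirichlet $L$-functions of Prime Modulus in Function Fields.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We prove the ratios conjecture of Conrey, Farmer, and Zirnbauer, coefficient by coefficient and with a power saving, for the Dirichlet $L$-functions of a single prime modulus $Q \in \Fq[t]$. There may be any fixed number of $L$-functions, and the Dirichlet series of the denominators may be taken up to any fixed power of $|Q|$, provided that the characteristic is large in terms of these two choices. The field is fixed, and there is no average over $Q$. We deduce that the zeros have sine-kernel statistics for any prescribed compact Fourier support, and we prove Hooley's conjecture on the variance of primes in progressions in the corresponding range. We also obtain the mixed even moments of derivatives of every order, which Andrade and Yiasemides found up to the fourth.
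\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Mean values of $L$-functions have been studied ever since Hardy and Littlewood, and then Ingham, found the second and fourth moments of the Riemann zeta-function. In 2000, Keating and Snaith \cite{KS} conjectured the leading term of every moment. The lower order terms were conjectured in \cite{CFKRS}, and the moments of the derivative in \cite{CRS}.

In 2008, Conrey, Farmer, and Zirnbauer \cite{CFZ} made a prediction that contains all of these. For Dirichlet characters, their ratios conjecture gives the average of
\begin{align*}
\prod_{i=1}^{k} \frac{L(\frac12+\alpha_i,\chi)\,L(\frac12+\alpha_i',\overline{\chi})}{L(\frac12+\beta_i,\chi)\,L(\frac12+\beta_i',\overline{\chi})} .
\end{align*}
The denominators give access to the zeros and to the primes. The conjecture leads to the correlations of zeros \cite{CS}, beginning with Montgomery's pair correlation \cite{Mon}, and to Hooley's conjecture \cite{Hoo} on the variance of primes in progressions.

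In function fields, the limit $q \longrightarrow \infty$ with $\deg Q$ fixed is understood through the work of Katz \cite{Katz13} and of Keating and Rudnick \cite{KR}. The limit that resembles the number field problem has $q$ fixed and $\deg Q \longrightarrow \infty$. Here, for a prime modulus, Tamam \cite{Tam} found the fourth moment, and Andrade and Yiasemides \cite{AY} found the mixed fourth moments of derivatives. Gao and Zhao \cite{GZ} obtained the order of magnitude of the higher moments. Andrade, Miller, Pratt, and Trinh \cite{AMPT} computed statistics of zeros for test functions of small Fourier support.

For large fixed $q$, Sawin \cite{Saw24} treated one-level densities and moments such as that of $L(\frac12,\chi)^k$. In \cite{Saw20} he reduced the absolute moments in a related unitary family to a hypothesis on the vanishing of cohomology. For quadratic characters, where one averages over the conductor, the moments were obtained by homological stability in \cite{BDPW, MPPRW}, and Wang \cite{Wang} extended this to ratios.

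In this paper we treat the ratios above for every sufficiently large prime modulus $Q$, when the characteristic is large. There are three steps.

First, we adjoin a bounded number of auxiliary primes to $Q$. The conjecture predicts that the resulting averages satisfy a linear recurrence. Together with the functional equation and the diagonal terms, the recurrence determines the average for $Q$ itself.

Second, we derive the recurrence from the vanishing of certain cohomology groups. As in \cite{Saw20, Saw24}, vanishing in a linear range is combined with an exponential bound for Betti numbers. To prove the vanishing we use microlocalisation \cite{KaS, Ver, Bry}, which moves the problem to the space of differential forms with simple poles at the modulus. There, most zeros of the form can be moved independently.

Third, the denominators produce polynomials with roots of very high multiplicity, which this local analysis cannot handle. We remove them by reducing the coefficients modulo $2$. The sheaf of the M\"obius function then breaks into pieces, each of which is the convolution of a sheaf with bounded multiplicities and a sheaf with small support.

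\section{Notation and Results}

Let $q$ be a power of the prime $p$. We write $\cM$ for the monic polynomials in $\Fq[t]$, and $|F| := q^{\deg F}$. The letters $P$ and $Q$ denote monic primes, and $n := \deg Q$. The functions of Euler, M\"obius, and von Mangoldt are $\phi$, $\mu$, and $\Lambda$. A character is \emph{even} if it is trivial on $\Fq^*$, and \emph{odd} otherwise.

Let $\chi$ be primitive of modulus $R \neq 1$, and put $X = q^{\frac12 - s}$. We set $\cL(X,\chi) := L(s,\chi)$ if $\chi$ is odd, and $\cL(X,\chi) := L(s,\chi)/(1-q^{-s})$ if $\chi$ is even. By Weil's theorem,
\begin{align*}
\cL(X,\chi) = \det (1 - X \Theta_\chi)
\end{align*}
for a unitary matrix $\Theta_\chi$ of size $\deg R - 1$ or $\deg R - 2$, respectively.

Fix a character $\vartheta$ of $\Fq^*$. We write $\langle \cdot \rangle$ for the average over the non-trivial characters modulo $Q$ that restrict to $\vartheta$, and $N \in \{n-1,n-2\}$ for the size of their matrices.

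\begin{definition}[Ratios]
Let $I := \{1, \ldots, 2k\}$, with $\ve_i := 1$ for $i \leq k$ and $\ve_i := -1$ for $i > k$. We define
\begin{align*}
\cR (X,Y;\chi) := \prod_{i \in I} \frac{\cL(X_i,\chi^{\ve_i})}{\cL(Y_i,\chi^{\ve_i})} .
\end{align*}
Let $\Sigma$ be the set of $\sigma \subseteq I$ with $\sum_{i \in \sigma} \ve_i = 0$, and put $X_\sigma := \prod_{i \in \sigma} X_i$. The vector $X^\sigma$ is obtained from $X$ by inverting each $X_i$ with $i \in \sigma$ and moving it to the opposite half.
\end{definition}

The order within each half will never matter. For $\chi$ of modulus $Q$, the functional equation gives
\begin{align} \label{FE}
\cR(X,Y;\chi) = X_\sigma^N \, \cR(X^\sigma,Y;\chi) .
\end{align}

\begin{definition}[The Conjectured Main Term]
Let $e_\infty := \prod_{i} (1-q^{-\frac12}Y_i)/(1-q^{-\frac12}X_i)$ if $\vartheta = 1$, and $e_\infty := 1$ otherwise. We define, by meromorphic continuation,
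\begin{align*}
\cD(X,Y) &:= e_\infty \sum_{\substack{F_i, H_i \in \cM \\ \prod (F_iH_i)^{\ve_i} = 1}} \; \prod_{i \in I} \frac{\mu(H_i) X_i^{\deg F_i} Y_i^{\deg H_i}}{|F_iH_i|^{\frac12}} , \\
\cT(X,Y) &:= \sum_{\sigma \in \Sigma} X_\sigma^N \, \cD(X^\sigma,Y) .
\end{align*}
\end{definition}

The ratios conjecture asserts that $\langle \cR \rangle$ is close to $\cT$. Both are power series in $Y$ whose coefficients are holomorphic near the torus $|X_i| = 1$ (see Lemma \ref{main term}). Our main result is the following.

\begin{theorem} \label{ratios theorem}
For all positive integers $k$ and $A$ there are $\delta > 0$ and $C_0$ with the following property. Suppose that $p \geq C_0$, that $Q$ is any prime of degree $n \geq C_0$, and that $\big| |X_i| - 1 \big| \leq \delta$ for all $i$. Then, for every $\vartheta$, each coefficient of total degree at most $An$ in $Y$ of
\begin{align*}
\big\langle \cR(X,Y;\chi) \big\rangle - \cT(X,Y)
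\end{align*}
has absolute value at most $|Q|^{-\delta}$.
\end{theorem}

The remaining coefficients can be estimated by Cauchy's inequality, using Lemma \ref{main term} and the Lindel\"of bounds for $L$ and $1/L$. For fixed $q$ and $\beta > 0$, with $|X_i| = 1$ and $|Y_i| \leq q^{-\beta}$, this gives the more familiar form
\begin{align*}
\langle \cR \rangle = \cT + O \big( |Q|^{-\min(\delta, A\beta) + \epsilon} \big).
\end{align*}
As Wang \cite{Wang} points out in the quadratic case, what matters for applications is that $A$ can be arbitrarily large.

Write the eigenvalues of $\Theta_\chi$ as $e^{2\pi i \gamma_l / N}$, where $l \in \mathbb{Z}$ and $\gamma_{l+N} = \gamma_l + N$. The $\gamma_l$ are the ordinates of the zeros of $L(s,\chi)$ on the critical line, scaled to have mean spacing $1$.

\begin{theorem} \label{zeros theorem}
Let $r$ and $A$ be positive integers, and let $p$ be sufficiently large in terms of them. Let $f$ be a Schwartz function on $\mathbb{R}^r$ whose Fourier transform is supported in $[-A,A]^r$. Then, uniformly for $y \in \mathbb{R}$,
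\begin{align*}
\bigg\langle \sum_{l_1, \ldots, l_r \text{ distinct}} f(\gamma_{l_1} - y, \ldots, \gamma_{l_r} - y) \bigg\rangle
\longrightarrow \int_{\mathbb{R}^r} f(x) \det \bigg( \frac{\sin \pi (x_a - x_b)}{\pi (x_a - x_b)} \bigg) \mathrm{d}x
\end{align*}
as $\deg Q \longrightarrow \infty$ with $Q$ prime.
\end{theorem}

The case $y = 0$ is the $r$-level density, and averaging over $y$ gives the $r$-level correlation. Next we have Hooley's conjecture, which Keating and Rudnick \cite{KR} proved in the limit $q \longrightarrow \infty$.

\begin{theorem} \label{primes theorem}
Let $A$ be a positive integer, and let $p$ and $\deg Q$ be sufficiently large in terms of $A$. For $1 \leq m \leq A \deg Q$ we have
\begin{align*}
\sum_{u \in (\Fq[t]/Q)^*} \bigg| \sum_{\substack{F \in \cM, \ \deg F = m \\ F \equiv u \bmod Q}} \Lambda(F) - \frac{q^m}{\phi(Q)} \bigg|^2 = q^m \big( \min (m, \deg Q) + O_A(1) \big) .
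\end{align*}
\end{theorem}

Finally, the special case $Y = 0$ extends the results of \cite{Tam, AY} to higher moments.

\begin{corollary} \label{moments corollary}
Let $p$ be sufficiently large in terms of $k$, and let $r_1, \ldots, r_k$ be non-negative integers with sum $r$. As $\deg Q \longrightarrow \infty$ with $Q$ prime,
\begin{align*}
\frac{1}{\phi(Q)} \sum_{\substack{\chi \bmod Q \\ \chi \neq \chi_0}} \prod_{i=1}^k \Big| L^{(r_i)} \Big( \frac12, \chi \Big) \Big|^2 = \big( a_k b + o(1) \big) (\log q)^{2r} (\deg Q)^{k^2+2r} ,
\end{align*}
where
\begin{align*}
a_k &:= \prod_P \Big( 1 - \frac{1}{|P|} \Big)^{k^2} \sum_{m \geq 0} \binom{m+k-1}{m}^2 |P|^{-m} , \\
b &:= \lim_{N \to \infty} N^{-k^2-2r} \int_{U(N)} \prod_{i=1}^k \bigg| \frac{\mathrm{d}^{r_i}}{\mathrm{d}X^{r_i}} \det(1 - XU) \Big|_{X=1} \bigg|^2 \mathrm{d}U .
\end{align*}
\end{corollary}

The lower bound for $p$ depends on $k$ and $A$, so we do not obtain unrestricted support over any one field. Also, our $\delta$ is far smaller than the conjectured $\frac12 - \epsilon$.

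\section{Preliminary Results}

Unless stated otherwise, implied constants and the letter $C$ depend only on $k$ and $A$. We begin with the main term. Put
\begin{align*}
\cD_0(X,Y) := \prod_{i \leq k < i'} \frac{(1 - X_iY_{i'})(1 - Y_iX_{i'})}{(1 - X_iX_{i'})(1 - Y_iY_{i'})} ,
\end{align*}
and define $\cT_0$ in the same way as $\cT$, with $\cD_0$ in place of $\cD$. For $N \geq k$, the function $\cT_0$ is the average of the corresponding ratio of characteristic polynomials over $U(N)$; see \cite{CFS, CFZ}.

\begin{lemma} \label{main term}
We have $\cD = \cA \cD_0$, where $\cA$ is holomorphic and bounded on the polydisc of radius $q^{1/5}$, and $\cA(Y,Y) = 1$. The function $\cT$ is holomorphic for $q^{-1/5} < |X_i| < q^{1/5}$ and $|Y_i| < 1$. For large $q$ and $n$, it is at most $n^{C}$ in absolute value when $\frac14 \leq |X_i| \leq 1$ and $|Y_i| \leq 1 - \frac1n$.
\end{lemma}

\begin{proof}
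Using $(1-w)^{-1} = \prod_P (1 - w^{\deg P}/|P|)^{-1}$, we find that $\cA/e_\infty$ has an Euler product whose factors are $1 + O(|P|^{-6/5})$ on the polydisc. Also, $\cD(Y,Y) = \cD_0(Y,Y) = 1$.

Put $x_i = X_i^{\ve_i}$. Then $\cT \prod_{i>k} x_i^N$ is the sum, over all $U \subseteq I$ of size $k$, of
\begin{align*}
\cD \big( ((x_i)_{i \notin U}, (x_i^{-1})_{i \in U}), Y \big) \prod_{i \in U} x_i^N .
\end{align*}
This sum is symmetric in the $x_i$ and has at most simple poles along $x_i = x_{i'}$, so it has no poles. The last claim follows from the maximum principle, on bounding each term on the tori $|X_i| \in \{ \frac{1}{4+i}, 1 + \frac{i}{n} \}$.
\end{proof}

We now collect what we need about \'etale sheaves. Varieties are over an algebraically closed field $\Bbbk \supseteq \Fq$, and $p > 3$. Unless stated otherwise, the coefficients are a finite field $\EE$ of characteristic $2$ containing the $p$-th roots of unity, and Tate twists are ignored. We fix a non-trivial additive character $\psi$, with Artin--Schreier sheaf $\cL_\psi$. Supports are always closed.

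We write $\cF \leq e$ if the perverse cohomology of $\cF$ vanishes in degrees above $e$. On a point this refers to ordinary cohomology. For $\cF \leq 0$ we use the following standard facts \cite{BBD} without comment.
\begin{itemize}
\item If the support of $\cF$ has dimension $d$, then $R\Gamma(\cF) \leq d$ and $R\Gamma_c(\cF) \leq d$.
\item The direct image of $\cF$ under an affine map is $\leq 0$. Hence $i^! \cF \leq 1$ if $i$ is a closed immersion whose complementary open immersion is affine.
\item Given a map, the restriction of $\cF$ to the geometric fibre over a point with $e$-dimensional closure is $\leq -e$. If $R\Gamma_c$ of every such fibre is $\leq b - 2e$, then $R\Gamma_c(\cF) \leq b$.
\end{itemize}

Let $S$ be a smooth closed subvariety of a smooth variety $X$. The \emph{microlocalisation} $\Mic_S \cF$ is the Fourier transform of Verdier's specialisation of $\cF$ along $S$. It is a complex on the conormal bundle. The next lemma combines the basic properties of these two operations, for which see \cite{Ver, Bry, Lau}; a recent account is \cite{SXY}.

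\begin{lemma} \label{mic}
\begin{enumerate}[(i)]
\item $\Mic_S$ is triangulated and perverse exact, and its values are monodromic. For pairs $S \times \{u\} \subset S \times T$, it commutes with proper direct images in $S$.
\item The compactly supported cohomology of $\Mic_S \cF$ on the fibre over $x \in S$ is $\cF_x[-\operatorname{codim} S]$.
\item Suppose that $g : X' \to X$ is smooth and restricts to a smooth map $S' \to S$. Then, up to a shift, $\Mic_{S'} g^* \cF$ is the pullback of $\Mic_S \cF$, extended by zero from the subbundle of covectors that come from $X$.
\item If $\cG$ is monodromic on a vector space $\LL$, then its costalk at $0$ is $R\Gamma_c(\LL,\cG)$, and $R\Gamma_c(\LL \setminus 0, \cG) \cong R\Gamma(\LL \setminus 0, \cG)[-1]$.
\end{enumerate}
\end{lemma}

Let $\Psi$ denote nearby cycles at $\hbar = 0$, where $\hbar$ is an extra variable. This functor is perverse exact, and it commutes with duality and with external products \cite[\S 4]{Ill}. It commutes with Fourier transforms, because these can be defined with either kind of direct image. For a function $\Phi$ we put
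\begin{align*}
\Psi_\Phi(\cF) := \Psi \big( \cF \otimes \cL_\psi(\Phi/\hbar) \big),
\end{align*}
so that $\Psi_{\Phi + \Phi'}(\cF \boxtimes \cF') = \Psi_\Phi(\cF) \boxtimes \Psi_{\Phi'}(\cF')$.

\begin{lemma} \label{phase}
Let $\cF$ be a complex on $S \times \LL$, and let $\Phi(v,\omega) = \omega \cdot v$ on $S \times \LL \times \LL^*$. Then $\Psi_\Phi(\cF)$ is supported on $v = 0$, and there it equals $\Mic_{S \times 0} \cF$ up to a shift.
\end{lemma}

\begin{proof}
The direct image of $\cF \otimes \cL_\psi(\Phi/\hbar)$ along $v$ is the Fourier transform of $\cF(x,\hbar v)$, whose nearby cycles are $\Mic_{S \times 0} \cF$. So it suffices to extend by zero to the projective closure of $\LL$ and to show that the nearby cycles vanish away from $v = 0$. There we can locally write $\Phi/\hbar = \omega'/f$, where $\omega'$ is a coordinate on $\LL^*$ and $f = \hbar/v_l$ for a suitable $l$. The function $f$ is regular and vanishes when $\hbar = 0$. The extension by zero of $\cL_\psi(\omega'/f)$ is universally locally acyclic for the projection that forgets $\omega'$ \cite[1.3.1.2]{Lau}. It can therefore be taken outside $\Psi$, and it is zero on the special fibre.
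\end{proof}

The next lemma is proved by the method of Katz \cite{Katz01}.

\begin{lemma} \label{betti}
Let $X \subseteq \Aff^m$ be defined by $r$ equations of degree at most $d$. The total dimension of $H_c^*(X)$, with coefficients in a rank one $\overline{\mathbb{Q}}_2$-local system with monodromy in $\{\pm 1\}$, is at most $C_d^{m+r}$.
\end{lemma}

\begin{proof}
The local system is trivial modulo $2$, so it suffices to treat $\mathbb{F}_2$-coefficients. If the equations are $f_i = 0$, then the smooth hypersurface $H : \sum y_i f_i = 1$ is an affine space bundle over $\Aff^m \setminus X$. So it suffices to bound the Betti numbers $b_i$ of $H$.

Let $H'$ be a generic hyperplane section, and let $e = \dim H$. By Artin vanishing and generic base change, restriction to $H'$ is bijective in degrees below $e-1$ and injective in degree $e-1$. Hence $b_i(H) \leq b_i(H')$ for $i < e$, and $b_e(H) \leq |\chi(H) - \chi(H')|$. We iterate this. The Euler characteristics can be computed with $\mathbb{Q}_2$-coefficients, so by \cite{Katz01} they are at most $12(d+4)^{m+r+1}$ in absolute value.
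\end{proof}

Lastly, we attach sheaves to strict polynomial functors over $\EE$. The construction is a form of Ringel duality \cite{Don}; compare \cite{Mau}. We identify $\PP^m$ with the space of effective divisors of degree $m$ on $\PP^1$. Exterior and divided powers are denoted by $\wedge^m$ and $\Gamma^m$.

\begin{lemma} \label{functors}
There is a triangulated functor $\cS$, from the bounded derived category of strict polynomial functors of degree $m$ to complexes on $\PP^m$, with the following properties. Here $\sF$ is any strict polynomial functor.
\begin{enumerate}[(i)]
\item We have $\cS(\wedge^m) = \EE[m]$ and $\cS(\sF) \leq 0$. Tensor products go to convolution under addition of divisors.
\item Suppose that the part of $\sF(\bigoplus V_\alpha)$ of multidegree $(m_\alpha)$ is a direct sum of products $\bigotimes \sF_\alpha(V_\alpha)$. Then, near a sum of disjoint divisors of degrees $m_\alpha$, the complex $\cS(\sF)$ is the corresponding sum of external products of the $\cS(\sF_\alpha)$.
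\item An external product of such complexes is preserved by any local change of the ordered points of the divisors, possibly depending on parameters, that commutes with the symmetric groups.
\item If all entries of all weights of $\sF$ are at most $K$, then $\cS(\sF)$ is obtained from the complexes $\cS(\wedge^{d_1} \otimes \cdots \otimes \wedge^{d_K})$ by shifts, cones, and direct summands.
\item $\cS(\Gamma^m)$ is the reduction of a complex of $\mathbb{Z}_2$-sheaves. Over $\mathbb{Q}_2$, that complex is the sign local system on reduced divisors, extended by zero and placed in degree $-m$. Its trace function is $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\wedge^{\mathbf{d}} = \wedge^{d_1} \otimes \wedge^{d_2} \otimes \cdots$. The summands of sums of these are the tilting functors. They have no higher extensions between them, and their bounded homotopy category is the derived category. For a functor as in (iv), only the $\wedge^{\mathbf{d}}$ with at most $K$ factors are needed. For these facts see \cite{Don}.

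Let $\pi : (\PP^1)^m \to \PP^m$ be the quotient map, and let $\sF_1$ be the $\mathfrak{S}_m$-module given by the weight $(1,\ldots,1)$. For tilting $\sF$ we define
\begin{align*}
\cS(\sF) := (\pi_* \EE \otimes \sF_1)^{\mathfrak{S}_m}[m],
\end{align*}
and we extend this to complexes term by term. In characteristic $2$, the module $(\wedge^{\mathbf{d}})_1$ is a permutation module. Hence $\cS(\wedge^{\mathbf{d}})$ is the direct image of $\EE[m]$ from $\prod \PP^{d_i}$. Under $\sF \mapsto \sF_1$, tensor products become induction, and the operation in (ii) becomes restriction. This proves (i)--(iv), apart from the bound $\cS(\sF) \leq 0$.

At a divisor with multiplicities $\mathbf{w} = (w_1, \ldots, w_r)$, the stalk for tilting $\sF$ is
\begin{align*}
\sF_1^{\mathfrak{S}_{\mathbf{w}}}[m] = \Hom(\wedge^{\mathbf{w}},\sF)[m].
\end{align*}
Indeed, the right side embeds naturally in the left. For $\sF = \wedge^{\mathbf{d}}$, both dimensions count the matrices of non-negative integers with row sums $\mathbf{w}$ and column sums $\mathbf{d}$. So the stalk for general $\sF$ is $R\Hom(\wedge^{\mathbf{w}},\sF)[m]$. The cobar complex
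\begin{align*}
0 \to \Gamma^w \to \cdots \to (\Gamma^1)^{\otimes w} \to \wedge^w \to 0
\end{align*}
is a projective resolution of length $w-1$ \cite{Akin}. Hence the stalk lies in degrees at most $-r$, as required.

For (v) we use the bar complex $(\wedge^1)^{\otimes m} \to \cdots \to \wedge^m$, which resolves $\Gamma^m$. Its differentials become alternating sums of trace maps, and these are defined over $\mathbb{Z}_2$. The underlying complex of $\mathfrak{S}_m$-modules is the augmented chain complex of the Coxeter sphere, whose homology is the sign representation.
\end{proof}

\section{Ratios: Reducing to Congruence Sums} \label{reduction section}

Fix $k$ and $A$, and put $C_1 := 8k+A+2$ and $C_2 := 2kC_1 + A$. We write $q^{o(n)}$ for a quantity that is at most $q^{\epsilon n}$ once $p$ and $n$ are large in terms of $\epsilon$, $k$, and $A$. Examples are $C^n$ and $q^{C(1+n/p)}$. For a series in $X$ and $Y$, let $\| \cdot \|$ be the sum of the absolute values of the coefficients whose total degree in $Y$ is at most $An$.

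\begin{definition}
A non-zero $\rho \in \overline{\mathbb{F}}_q(t)$ is \emph{exceptional} if it has degree at most $C_2 n$, has at most $n/4$ distinct finite zeros and poles, and takes one finite non-zero value at $n/2$ or more roots of $Q$. We let $\cE_P$ be the set of units modulo $P$ that agree, at all roots of $P$, with some exceptional function.
\end{definition}

The set $\cE_P$ contains $1$ and is stable under multiplication by $\Fq^*$.

\begin{lemma} \label{exceptional}
If $\deg P \leq n$, then $|\cE_P| \leq q^{o(n)}$.
\end{lemma}

\begin{proof}
Write $\rho = \kappa F/G$ with $F$ and $G$ monic and coprime. At the cost of a factor $C^n$, we fix their degrees and a set of $\lceil n/2 \rceil$ roots of $Q$ on which $F/G$ takes a constant value $\kappa'$. We weaken the condition on zeros and poles to
\begin{align*}
(F'G - FG')H = FGH_1,
\end{align*}
with $H$ monic of degree $\lfloor n/4 \rfloor$. These conditions, together with the residue of $\rho$ modulo $P$, are described by equations of bounded degree in $O(n)$ variables. By B\'ezout's theorem, the residues therefore lie in a variety of total degree at most $C^n$.

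Its dimension is at most $1 + 2C_2n/p$. To see this, fix the orders of all zeros and poles, the scalar $\kappa$, and the positions of those whose order is divisible by $p$. There remain at most $n/4$ positions $r_l$, with orders $w_l$ prime to $p$. Along a tangent vector, the function
\begin{align} \label{cauchy}
\frac{\dot{\kappa}'}{\kappa'} + \sum_l \frac{w_l \dot{r}_l}{t - r_l}
\end{align}
vanishes at more points than it has poles, so the tangent vector is zero. Finally, a variety of dimension $e$ and degree $d$ has at most $dq^e$ points with coordinates in $\Fq$.
\end{proof}

We now define a variant of the congruence condition for each $\sigma \in \Sigma$. Let $\psi_P$ be the additive character of $\Fq[t]/P$ obtained from $\psi$ by the trace. For $x \in (\Fq[t]/P)^I$ and a unit $v$, put
\begin{align*}
w_P^\sigma(x,v) := |P|^{-\frac{|\sigma|}{2}} \sum_y \psi_P \Big( \sum_{i \in \sigma} \ve_i x_i y_i \Big) .
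\end{align*}
The sum is over tuples of units $(y_i)_{i \in I}$ such that $y_i = x_i$ for $i \notin \sigma$ and
\begin{align*}
\prod_{i \notin \sigma} y_i^{\ve_i} \prod_{i \in \sigma} y_i^{-\ve_i} = v.
\end{align*}
Thus $w_P^\emptyset$ detects the congruence $\prod x_i^{\ve_i} \equiv v$, and $w_P^\sigma$ detects the congruence that arises after applying (\ref{FE}).

Let $R$ be a square-free multiple of $Q$ with $\deg R \leq C_1 n$, and assign a \emph{type} $\sigma(P) \in \Sigma$ to each $P \mid R$. For a unit $u$ modulo $R$, define
\begin{align*}
\Xi(u) := \sum_{\substack{F_i, H_i \in \cM \\ (H_i,R) = 1}} \; \prod_{i \in I} \frac{\mu(H_i) X_i^{\deg F_i} Y_i^{\deg H_i}}{|F_iH_i|^{\frac12}} \prod_{P \mid R} w_P^{\sigma(P)} \Big( (F_i), u \prod_i H_i^{-\ve_i} \Big) .
\end{align*}
Let $\overline{\Xi}$ be its mean over $u$.

\begin{lemma} \label{mellin}
Let $\chi$ be a non-trivial character modulo $R$ that restricts to $\vartheta$, and let it be induced by the primitive character $\chi^*$ modulo $R^*$. Then
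\begin{align*}
\sum_u \chi(u) \Xi(u) = e_\infty^{-1} \, \cR(X,Y;\chi^*) \prod_{P \mid R/R^*} e_P ,
\end{align*}
where $\| e_P - X_{\sigma(P)}^{\deg P} \| \ll |P|^{-\frac12}$. This sum has degree at most $\deg R$ in each $X_i$, and norm at most $C^n$.
\end{lemma}

\begin{proof}
Write $\sigma = \sigma(P)$, and let $\chi_P$ be the component of $\chi$ at $P$. If $\chi_P \neq 1$, then $\sum_v \chi_P(v) w_P^\sigma(x,v) = \prod_i \chi_P^{\ve_i}(x_i)$, because the Gauss sums occur in conjugate pairs. If $\chi_P = 1$, then the sum over $v$ is
\begin{align*}
\prod_{i \notin \sigma} (1 - \mathbf{1}_{x_i = 0}) \prod_{i \in \sigma} \big( |P|^{\frac12} \mathbf{1}_{x_i = 0} - |P|^{-\frac12} \big) .
\end{align*}
With $\theta = \chi^*(P)$ and $j = \deg P$, this gives the formula with
\begin{align*}
e_P = \frac{\prod_{i \notin \sigma} (1 - \theta^{\ve_i} X_i^{j} |P|^{-\frac12}) \prod_{i \in \sigma} (\theta^{\ve_i} X_i^{j} - |P|^{-\frac12})}{\prod_{i \in I} (1 - \theta^{\ve_i} Y_i^{j} |P|^{-\frac12})} .
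\end{align*}
The bound for the norm holds because $\Theta_{\chi^*}$ is unitary.
\end{proof}

The following estimate is the main step. We prove it in Section \ref{geometry section}.

\begin{proposition} \label{key}
There is $\delta_0 = \delta_0(k,A) \in (0,1)$ with the following property. Suppose that $u$ is congruent to a constant modulo $Q$, and that for every $\sigma \in \Sigma$ there is a prime $P \mid R$ of type $\sigma$ with $u \bmod P \notin \cE_P$. Then
\begin{align*}
\| \Xi(u) - \overline{\Xi} \| \leq q^{-\delta_0 n + o(n)} .
\end{align*}
\end{proposition}

Put $j := \lfloor \delta_0 n / (2|\Sigma|) \rfloor$ and $\ell := \lceil (8k+A)n/j \rceil$, so that $\ell = O(1)$. Choose $\ell + |\Sigma|$ distinct primes of degree $j$. For a set $\cI$ of these, let $Q_\cI := Q \prod_{P \in \cI} P$, which has degree at most $C_1 n$. We define
\begin{align*}
S_\cI := \frac{q-1}{\phi(Q_\cI)} \sum_{\chi} \cR(X,Y;\chi) \prod_{P \in \cI} E_P(\chi) ,
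\qquad E_P(\chi) := \sum_{v \in \cE_P} \overline{\chi}_P(v) ,
\end{align*}
where $\chi$ runs over the primitive characters modulo $Q_\cI$ that restrict to $\vartheta$. Let $S_i$ be the mean of $S_\cI$ over the sets of size $i$, and let $\nabla$ be the shift $S_i \mapsto S_{i+1}$.

\begin{proposition} \label{recurrence}
For $0 \leq i \leq \ell$ we have
\begin{align*}
\Big\| \prod_{\sigma \in \Sigma} (\nabla - X_\sigma^j) \, S_i \Big\| \leq q^{-\frac{j}{2} + o(n)} .
\end{align*}
\end{proposition}

\begin{proof}
Take $\cI$ of size $i$, and distinct primes $P_\sigma \notin \cI$ from our list. Let $R = Q_\cI \prod_\sigma P_\sigma$. Give $P_\sigma$ the type $\sigma$, and give the other primes the type $\emptyset$. We sum $\vartheta(\kappa)(\Xi(u) - \overline{\Xi})$ over all $\kappa \in \Fq^*$ and all $u$ such that
\begin{align*}
u \equiv \kappa \bmod Q, \qquad u \in \cE_P \ \ (P \in \cI), \qquad u \notin \cE_{P_\sigma} \ \ (\sigma \in \Sigma).
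\end{align*}
By Lemma \ref{exceptional} and Proposition \ref{key}, the result has norm at most $q^{|\Sigma| j - \delta_0 n + o(n)} \leq q^{-j+o(n)}$.

On the other hand, we can expand in characters. Since $E_P(\chi) = 0$ unless $\chi_P$ is even, the result is
\begin{align*}
\frac{q-1}{\phi(R)} \sum_{\substack{\chi \neq \chi_0 \\ \chi|_{\Fq^*} = \vartheta}} \prod_{P \in \cI} E_P(\chi) \prod_{\sigma} \Big( \phi(P_\sigma) \mathbf{1}_{\chi_{P_\sigma} = 1} - E_{P_\sigma}(\chi) \Big) \sum_u \chi(u) \Xi(u) .
\end{align*}
Expand the product over $\sigma$. If $\mathcal{J}$ is the set of $P_\sigma$ at which the second term is chosen, then we have a sum over characters modulo $Q_{\cI \cup \mathcal{J}}$. Only a proportion $O(q^{-j})$ of all characters of this modulus are imprimitive. So, by Lemma \ref{mellin}, the result is
\begin{align*}
e_\infty^{-1} \sum_{\mathcal{J}} (-1)^{|\mathcal{J}|} S_{\cI \cup \mathcal{J}} \prod_{P_\sigma \notin \mathcal{J}} X_\sigma^j ,
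\end{align*}
up to an error of norm $q^{-j/2+o(n)}$. We multiply by $e_\infty$ and average over $\cI$ and the $P_\sigma$.
\end{proof}

\begin{lemma} \label{diagonal}
Every coefficient of $S_i - \cD$ whose total degree $d$ in $X$ and $Y$ is at most $ij$ has absolute value at most $q^{-j+o(n)}$.
\end{lemma}

\begin{proof}
In $e_\infty^{-1} S_\cI$ we include the imprimitive characters, each with its own Dirichlet series. The non-trivial ones contribute $q^{-j+o(n)}$, and the trivial one contributes at most $q^{d/2 - n - ij + o(n)}$. By orthogonality, we are left with $q^{-d/2}$ times a sum, with bounded weights, over the tuples for which $\rho = \prod (F_iH_i)^{\ve_i}$ is constant modulo $Q$ and lies in $\cE_P$ for all $P \in \cI$.

The degrees of the $F_i$ and $H_i$ are fixed, and $d < \deg Q_\cI$. So $\rho$ is determined by its residue, and there are $q^{o(n)}$ possibilities for it. If $\rho \neq 1$, then $\rho$ has degree at least $n$, and it arises from at most $C^n q^{(d-n)/2}$ tuples. The tuples with $\rho = 1$ give $e_\infty^{-1} \cD$, apart from at most $C^n q^{d/2-j}$ tuples that are not coprime to $Q_\cI$.
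\end{proof}

\section{Ratios: Handling the Congruence Sums} \label{geometry section}

In this section we prove Proposition \ref{key}. We first write the coefficients of $\Xi$ as trace functions.

Let $Z \subset \PP^1$ consist of the roots of $R$, each with the type of its prime, and of $\infty$, with type $\emptyset$. Put $M := |Z| - 2$, so that $n \leq M \leq C_1 n$. Let $T := \Gm^Z/\Gm$. We represent $u \in T$ by the vector with $u_\infty = 1$, and then $T(\Fq) = (\Fq[t]/R)^*$. The cotangent space of $T$ is identified, through residues, with
\begin{align*}
V := H^0(\PP^1,\Omega^1(Z)) , \qquad \dim V = M+1 .
\end{align*}
A non-zero $\omega \in V$ has a divisor of zeros $\lambda := \operatorname{div} \omega + Z$, of degree $M$. A point of $Z$ lies in $\lambda$ exactly when the residue of $\omega$ there is zero.

Let $I'$ be a second copy of $I$, indexing the denominators, and put $J := I \sqcup I'$. Fix degrees $d_i$ for $i \in J$, with $\sum_{I'} d_i \leq An$. By Lemma \ref{mellin} we may assume that $d := \sum_J d_i \leq C_2 n$. Let $\DD := \prod_J \PP^{d_i}$. For $D = (D_i) \in \DD$, let $\rho$ be a rational function whose divisor on $\Aff^1$ is $\sum \ve_i D_i$.

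The formula for $w^\sigma_P$ defines a complex $\cW^\sigma$ on $\Aff^J \times \Gm$. It has the trace function
\begin{align*}
w^\sigma \Big( (x_i)_{i \in I}, v \prod_{i \in I'} x_i^{-\ve_i} \Big),
\end{align*}
and it is extended by zero across $x_i = 0$ for $i \in I'$. Let $\cW$ be the direct image with proper supports of $\boxtimes_{z} \cW^{\sigma(z)}$ on $\Aff^{J \times Z} \times T$. It is equivariant for $\TT := \Gm^{J \times Z}$, which acts on $T$ through $(\prod_i g_{iz}^{\ve_i})_z$.

Let $W_i$ be the space of binary forms of degree $d_i$, and put $W^\circ := \prod (W_i \setminus 0)$. Evaluation on $Z$ gives a map
\begin{align} \label{smooth}
\TT \times W^\circ \longrightarrow \Aff^{J \times Z} , \qquad (g,f) \longmapsto (g_{iz} f_i(z)) .
\end{align}
This map is smooth, because a non-zero form of degree $d_i$ has at most $d_i$ zeros, and values at these points can be prescribed freely. The pullback of $\cW$ to $W^\circ \times T$ descends to $\DD \times T$.

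Let $\sF_i$ be a functor of degree $d_i$ for each $i \in I'$, and let $\sF_i := \wedge^{d_i}$ for $i \in I$. We define
\begin{align*}
\cF := \cW \otimes \boxtimes_{i \in J} \, \cS(\sF_i) ,
\end{align*}
and we let $\cK$ be the direct image of $\cF$ on $T$. When $\sF_i = \Gamma^{d_i}$ for $i \in I'$, Lemma \ref{functors}(v) lifts $\cK$ to characteristic zero. The lift is mixed of weight at most $d$, and its trace at $u$ is $\pm q^{d/2}$ times the coefficient of $\Xi(u)$ with exponents $(d_i)$.

We have $\cF \leq 0$. Indeed, omit the denominators at first. Then each $\cW^\sigma[2k]$ is the Fourier transform of a perverse sheaf. The map $\Gm^Z \to T$ is injective on the non-zero stalks, because $\infty$ has type $\emptyset$. The claim now follows from the smoothness of (\ref{smooth}). The denominators enter only through an external product, a translation of $T$, and an extension by zero.

If some $\sF_i$ is a product of exterior powers, then we can \emph{split} the index $i$ into several indices, replacing $x_{iz}$ by a product of coordinates. After splitting all such indices, $\cF$ is a finite direct image of the pullback of a $\TT$-equivariant complex.

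\begin{lemma} \label{lisse}
There is a distinguished triangle $\cK' \to \cK \to \cU$ in which $\cK' \leq 0$ and the cohomology sheaves of $\cU$ are successive extensions of constant sheaves. The same holds for the lift to characteristic zero.
\end{lemma}

\begin{proof}
We take the perverse truncation. Fix $z \in Z$, and let $\iota$ be the inclusion of the locus where some $D_i$ contains $z$. The complement is affine over $T$. So each perverse cohomology sheaf of $\cK$ in positive degree is a quotient of one of the direct image of $\iota^! \cF$.

We claim that this direct image is built from complexes pulled back from $T/\Gm^{\{z\}}$. We may assume that the $\sF_i$ are products of exterior powers, and split. By smoothness, $\iota^! \cF$ then comes from an equivariant complex supported on $\prod_i x_{iz} = 0$. On a stratum where $x_{iz} = 0$, the factor $(i,z)$ of $\TT$ acts only on $T$, as the subgroup $\Gm^{\{z\}}$. This proves the claim.

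By \cite[4.2.6]{BBD}, every perverse composition factor of $\cU$ is pulled back from $T/\Gm^{\{z\}}$. As this holds for all $z$, it is constant.
\end{proof}

Let $B > 4A$ be a power of $2$. Let $\overline{\Gamma}{}^m \subseteq \Gamma^m$ be spanned by the monomials whose exponents are all less than $B$. We write $\sF^{(B^r)}$ for the twist of $\sF$ by the $B^r$-th power map.

\emph{From here until the end of the proof of Proposition \ref{vanishing}, $K \geq B$ is a power of $B$, we have $p > 4kK$, and each $\sF_i$ with $i \in I'$ has the form}
\begin{align} \label{truncated}
\bigotimes_{B^r < K} \big( \overline{\Gamma}{}^{m_r} \big)^{(B^r)} .
\end{align}
The weights of (\ref{truncated}) have entries less than $K$. Lemma \ref{functors}(ii) applies to it, and any factor $\sF_\alpha$ of degree $m_\alpha < B$ is $\Gamma^{m_\alpha}$.

Fix $u \in T$, and let $\cN$ be the restriction of $\Mic_{\DD \times u} \cF$ to $\DD \times (V \setminus 0)$. Then $\cN \leq 0$.

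\begin{lemma} \label{support}
\begin{enumerate}[(i)]
\item On the support of $\cN$ we have
\begin{align} \label{inequalities}
D_i \leq \lambda \quad (i \in I), \qquad D_i \leq K\lambda \quad (i \in I').
\end{align}
\item Near a point of the support, $\cN$ is unchanged if the points of $Z$ outside $\lambda$ are given the type $\emptyset$. In particular, $\rho$ can be scaled so that $\rho(z) = u_z$ at all finite $z \in Z$ outside $\lambda$. We always scale it in this way.
\item Let $\sigma \in \Sigma$. Replacing $D_i$ by $\lambda - D_i$ for $i \in \sigma$ identifies $\cN$, locally and up to a shift, with a complex $\cN^\sigma$ of the same kind. For $\cN^\sigma$, the signs $\ve_i$ with $i \in \sigma$ are reversed, and each type is replaced by its symmetric difference with $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{functors}(iv), we may split each $i \in I'$ into $K$ indices and prove that $D_i \leq \lambda$ for every index. Let $W \subseteq \Aff^{J \times Z}$ be the image of $\prod W_i$. We map $\TT \times W^\circ$ to $\Aff^{J \times Z}$ by (\ref{smooth}), and to $\DD \times T$ by $(g,f) \mapsto (\operatorname{div} f, g^{-1}u)$. By equivariance, the pullbacks of $\cW|_u$ and of $\cF$ agree up to a shift.

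We apply Lemma \ref{mic}(iii) to both maps, along $\{1\} \times W^\circ$. A vector conormal to $W$ is a tuple of sections $\xi_i \in H^0(\Omega^1(Z)(-d_i))$. It gives the same covector on $\TT$ as $\omega$ does exactly when
\begin{align} \label{moment map}
f_i \xi_i = -\ve_i \omega \quad \text{for all } i .
\end{align}
So, over $W^\circ$, the complex $\Mic_W(\cW|_u)$ and the pullback of $\Mic_{\DD \times u} \cF$ are the same complex, supported on (\ref{moment map}). This proves (i).

(ii) Where all $x_i$ are non-zero, $\cW^\sigma$ depends only on $a = v \prod x_i^{-\ve_i}$. It is the multiplicative convolution of $|\sigma|/2$ complexes, each with trace function
\begin{align*}
q^{-1} \sum_{y \neq 0} \psi(y(1-a)) = \mathbf{1}_{a=1} - q^{-1}.
\end{align*}
Restoring $y = 0$ gives a map $\cW^\sigma \to \cW^\emptyset$ whose cone is built from constant sheaves. By Lemma \ref{mic}(iii), the cone affects $\cN$ only where the residue of $\omega$ at $z$ is zero.

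(iii) We may assume that $d_i \leq M$ for $i \in I$. We repeat the comparison in (i) for the indices in $I$ only, keeping the divisors of the denominators as parameters. This identifies $\cN$ with $\Mic_W \mathcal{C}$, for a complex $\mathcal{C}$ that is invariant under scaling any one block $\Aff^{\{i\} \times Z}$.

Let $\mathcal{C}^\sigma$ be its Fourier transform in the blocks $i \in \sigma$, with kernel $\psi(-\sum \ve_i x_{iz} x'_{iz})$. By Fourier inversion, $\mathcal{C}^\sigma$ is the complex for the new signs and types. The space $W_i^\perp$ consists of the values of the forms of degree $M - d_i$, multiplied by constants that depend only on $z$. These constants cancel because $\sigma \in \Sigma$.

Choose a complement to each $W_i$, and let $\cH(f,\xi)$ be the Fourier transform of $\mathcal{C}$ along these complements. Then
\begin{align*}
\Mic_W \mathcal{C} = \Psi \, \cH(f,\xi/\hbar) .
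\end{align*}
The same formula for $\mathcal{C}^\sigma$ involves the same $\cH$, up to signs, except that for $i \in \sigma$ it is $f_i$ rather than $\xi_i$ that is divided by $\hbar$. The two agree, because $\cH$ is invariant under $(f_i,\xi_i) \mapsto (\hbar f_i, \xi_i/\hbar)$. By (\ref{moment map}), exchanging $f_i$ and $\xi_i$ replaces $D_i$ by $\lambda - D_i$.
\end{proof}

\begin{definition}
Let $(D,\lambda)$ satisfy (\ref{inequalities}). A root $r$ of $\lambda$ is \emph{ordinary} if it is simple, lies outside $Z$, and satisfies $\sum \ve_i \ord_r D_i = 0$. The \emph{defect} is $M$ minus the number of ordinary roots. The \emph{size} is the degree of the part of $\lambda + \sum D_i$ at the roots that are not ordinary.
\end{definition}

\begin{lemma} \label{defect}
The points of the support of $\cN$ with defect at least $2c$ form a set of dimension at most $M - c$ in $\DD \times \PP(V)$.
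\end{lemma}

\begin{proof}
Fix all multiplicities. Outside $Z$, let there be $n_1$ ordinary roots, $n_2$ other simple roots, and $n_3$ multiple roots. The defect is $M - n_1 \geq 2n_3$. At least $n_2 + 1$ finite points of $Z$ lie outside $\lambda$, and $\rho$ is prescribed there. At the $n_2$ roots, the order of $\rho$ is non-zero and less than $p$ in absolute value. The argument with (\ref{cauchy}) shows that these roots have finitely many possible positions once the multiple roots are fixed. So the dimension is at most $n_1 + n_3 \leq M - c$.
\end{proof}

We next show that $\cN$ factorises locally over the roots of $\lambda$.

\begin{lemma} \label{local}
Take a point of the support of $\cN$ of size at most $M/4$, and partition its non-ordinary roots into groups $\alpha$. \'Etale locally, and up to a shift, $\cN$ is a direct sum of complexes
\begin{align*}
\Psi_{\Phi_o}(\cF_o) \otimes \bigotimes_\alpha \Psi_{\eta_\alpha \cdot g_\alpha}(\cF_\alpha)
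\end{align*}
with the following properties.
\begin{enumerate}[(a)]
\item $\cF_\alpha$ lives on the space $X_\alpha$ of the parts of the $D_i$ near $\alpha$, with one further coordinate for each $z \in \alpha \cap Z$. It is the product of the factors $\cS(\sF_{i,\alpha})$ of Lemma \ref{functors}(ii) and of the $\cW^{\sigma(z)}$ for these $z$. Also, $g_\alpha$ is a vector of functions on $X_\alpha$, and $\eta_\alpha$ is a vector of independent variables.
\item Consider the locus where (\ref{inequalities}) holds and $\sum \ve_i D_i$ is the same as at the given point. On it, the first factor and the further coordinates are constant, and $g_\alpha = 0$. Moreover, $\eta_\alpha$ depends only on the point of $X_\alpha$ and on $\omega$ modulo a divisor near $\alpha$. This divisor is determined by the point of $X_\alpha$, and its degree is at most the size.
\end{enumerate}
\end{lemma}

\begin{proof}
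Apply Lemma \ref{support}(ii). Change the coordinate $t$ so that $\infty$ is a point of $Z$ outside $\lambda$, which only translates $u$. Write $\omega = \sum \omega_z \, \mathrm{d}t/(t-z)$, with $z$ running over the finite points of $Z$. By Lemma \ref{phase},
\begin{align*}
\cN = \Psi_\Phi(\cF), \qquad \Phi = \omega \cdot (v/u - 1) = \sum_z \omega_z (v_z/u_z - 1).
\end{align*}

Represent the divisors by monic polynomials. Their ratio factorises as $\rho_o \prod \rho_\alpha$, where $\rho_o$ comes from the points near the ordinary roots. For $z$ outside $\lambda$, the sheaf imposes $v_z = \rho_o(z) \prod \rho_\alpha(z)$. For $z \in \alpha$, we define the further coordinate $v_z'$ by
\begin{align*}
v_z = v_z' \rho_o(z) \prod_{\beta \neq \alpha} \rho_\beta(z).
\end{align*}
By equivariance, $\cF$ is now a sum of external products. We have $v/u = \rho_o \prod h_\alpha$, where $h_\alpha$ is a vector of functions on $X_\alpha$. Its $z$-th entry is $v_z'$ for $z \in \alpha$ and $\rho_\alpha(z)$ otherwise, in each case divided by its value at the given point. With products of vectors taken entry by entry, and with $\omega' = \omega \prod h_\alpha$, we obtain
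\begin{align} \label{telescoping}
\Phi = \omega' \cdot (\rho_o - 1) + \sum_\alpha \Big( \omega \prod_{\beta < \alpha} h_\beta \Big) \cdot (h_\alpha - 1) .
\end{align}

Consider the first term as a function of the ordered points of the $D_i$ near the ordinary roots. It has a critical point, with value $0$, where these points lie at the nearby zeros of $\omega'$. The Hessian has one block for each ordinary root. If $\ve$ is the vector of signs of the points at that root, then the block is a non-zero multiple of $\ve \ve^{\mathsf{T}} - \operatorname{diag}(\ve)$. This is invertible because the entries of $\ve$ sum to zero.

So the first term is $y^{\mathsf{T}} H y$, where $y$ is the displacement from the critical point and $H = H(y,\omega')$ is symmetric, with invertible initial value $H_0$. Since $p > K$, we can make $H$ equivariant for the symmetric groups by averaging. The substitution $y' = (H_0^{-1}H)^{1/2} y$ turns the term into a fixed quadratic form $\Phi_o(y')$. By Lemma \ref{functors}(iii), it preserves the sheaf.

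For the other terms, observe that off $\alpha$ we have $h_\alpha - 1 = G_\alpha/B_\alpha$. Here $B_\alpha$ is monic, with roots near $\alpha$, of degree equal to that of the part of $\sum D_i$ at $\alpha$, and $\deg G_\alpha < \deg B_\alpha$. Hence
\begin{align} \label{expansion}
h_\alpha - 1 = \sum_l g_{\alpha l} \mathbf{e}_{\alpha l} ,
\end{align}
where the $\mathbf{e}_{\alpha l}$ are the coordinate vectors for $z \in \alpha \cap Z$, and the vectors of values off $\alpha$ of $t^l/B_\alpha$ for $l < \deg B_\alpha$. All these vectors, for all $\alpha$ together, are linearly independent at the given point. Indeed, a relation gives a rational function with at most $M/4$ poles that vanishes on the points of $Z$ outside $\lambda$. Therefore the functions
\begin{align*}
\eta_{\alpha l} := \Big( \omega \prod_{\beta < \alpha} h_\beta \Big) \cdot \mathbf{e}_{\alpha l}
\end{align*}
can be taken as some of the coordinates on $V$. Now (\ref{telescoping}) is a sum of functions of separate variables, which gives the factorisation and (a).

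On the locus in (b) we have $h_\alpha = 1$, $\omega' = \omega$, and $y' = 0$. The last claim follows from the residue theorem applied to $\omega t^l/B_\alpha$.
\end{proof}

We note that the proof allows any expansion (\ref{expansion}) for which the vectors $\mathbf{e}_{\alpha l}$ are linearly independent.

A \emph{label} is a vector $\tau \in \{0,1\}^I \times \{0,\ldots,K\}^{I'}$. It records the multiplicities of the $D_i$ at a simple root of $\lambda$. We call $\tau$ \emph{light} if $\sum_J \ve_i \tau_i = 0$ and $\sum_{I'} \tau_i \leq 2A$. The light labels that vanish on $I'$ are identified with the elements of $\Sigma$. The next lemma concerns the other light labels. It is the reason why the denominators produce no further main terms.

\begin{lemma} \label{airy}
Let $\tau \notin \Sigma$ be light. Put $\mathsf{G}_i = \wedge^{2\tau_i}$ for $i \in I$, and $\mathsf{G}_i = \Gamma^{2\tau_i}$ for $i \in I'$. On $\prod_J \Sym^{2\tau_i} \Aff^1 \times \Aff^1$, let
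\begin{align*}
\mathcal{P} = \big( \boxtimes_{i \in J} \, \cS(\mathsf{G}_i) \big) [1] , \qquad \Phi(D,s) = \sum_{i \in J} \ve_i \sum_{y \in D_i} \Big( \frac{y^3}{3} - sy \Big) .
\end{align*}
Let $\cG_\tau$ be the restriction of $\Psi_\Phi(\mathcal{P})$ to the line $D_i = \tau_i \operatorname{div}(y^2 - s)$. Then $\cG_\tau \leq 0$, its generic stalk is non-zero in degree $-1$, and its costalk at $s = 0$ is $\leq 0$.
\end{lemma}

\begin{proof}
The first claim is clear. Let
\begin{align*}
\cH^{\pm} = H_c^1 \big( \Aff^1, \cL_\psi( \pm (y^3/3 - sy)/\hbar) \big).
\end{align*}
These are the pullbacks, under $s\hbar^{-2/3}$, of Airy sheaves on $\Aff^1$. An Airy sheaf is lisse of rank two, and it is irreducible because its slopes at infinity are $3/2$.

By the symmetric K\"unneth formula \cite[XVII, 5.5.21]{SGA4}, applied to exterior powers and then to the bar complex, the direct image of $\mathcal{P} \otimes \cL_\psi(\Phi/\hbar)$ along $D$ is $\cV[1]$, where
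\begin{align*}
\cV = \bigotimes_{i \in J} \mathsf{G}_i(\cH^{\ve_i}).
\end{align*}
This direct image commutes with $\Psi$, because there are no nearby cycles at infinity. Indeed, for ordered points, the substitution $y'^3 = y^3 - 3sy$ near infinity splits off the factor $\cL_\psi(\pm y'^3/3\hbar)$, whose nearby cycles are supported at $y' = 0$. The sheaves $\cS(\wedge^{\mathbf{d}})$ are perverse subquotients of the sheaf for ordered points, so the claim holds for them too.

Near a point with $s \neq 0$, stationary phase splits $\cH^{\pm}$ into two lines, which belong to $y = \sqrt{s}$ and $y = -\sqrt{s}$. By the K\"unneth formula, the stalk of $\Psi_\Phi(\mathcal{P})$ at
\begin{align*}
D_i = a_i [\sqrt{s}] + b_i [-\sqrt{s}]
\end{align*}
is the space of weight $(a_i,b_i)_i$ in $\cV[1]$ if $\sum \ve_i (a_i - b_i) = 0$. The other weight spaces have non-trivial Artin--Schreier monodromy and do not contribute. So the generic stalk of $\cG_\tau$ is the line of weight $(\tau_i,\tau_i)_i$.

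The costalk at $0$ is $\leq 1$, and its cohomology in degree $1$ is dual to the space of local maps $\cG_\tau \to \EE[1]$. Suppose that there is a non-zero such map. Composing it with $\Psi \cV[1] \to \cG_\tau$ gives a section of $\cV^\vee$ on the Milnor fibre at $s = 0$. This section spans the line of weight $(\tau_i,\tau_i)_i$. Blowing up $s = \hbar^{2/3} = 0$ produces a line with coordinate $s\hbar^{-2/3}$, over which $\cV$ extends as a lisse sheaf. So the section is invariant under the full monodromy group of the Airy sheaves.

The section is a pure tensor. For some $i \in I'$ with $\tau_i > 0$, it has the factor $(e_1e_2)^{\tau_i}$ in $\Sym^{2\tau_i}$, where $e_1$ and $e_2$ form a basis. By unique factorisation, the monodromy permutes the lines spanned by $e_1$ and $e_2$. It fixes both, since $\Aff^1$ has no connected \'etale double cover. This contradicts irreducibility.
\end{proof}

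\begin{proposition} \label{vanishing}
For every sufficiently small $c_0 > 0$, in terms of $k$ and $A$ only, the following holds with $c = \lfloor c_0 n/K \rfloor \geq 1$. Suppose that for each $\sigma \in \Sigma$ there is a finite $z_\sigma \in Z$, of type $\sigma$, such that $\rho(z_\sigma) \neq u_{z_\sigma}$ at all points of the support of $\cN$ with defect less than $2c$. Then $\cK'_u \leq 1 - c$.
\end{proposition}

\begin{proof}
By Lemma \ref{mic}, the complex $\Mic_u \cK'$ is $\leq 0$, and its compactly supported cohomology is $\cK'_u[-M-1]$. Away from $0$ it is the direct image of $\cN$. So it suffices to prove that
\begin{align} \label{goal}
R\Gamma_c(\cN) \leq M + 2 - c .
\end{align}

\emph{Step 1: Stratification.} We stratify the set of $(D,\lambda)$ that satisfy (\ref{inequalities}). First, for each $\sigma$, we fix the multiplicities at $z_\sigma$ of $\lambda - D_i$ for $i \in \sigma$ and of $D_i$ for $i \notin \sigma$. The vector of multiplicities of $(\lambda,D)$ at $z_\sigma$ is then the smallest one allowed by (\ref{inequalities}), plus an arbitrary non-negative multiple of $(1,\sigma)$. After these smallest parts are removed, we can write
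\begin{align} \label{decomposition}
(\lambda,D) = \sum_\tau \lambda_\tau \cdot (1,\tau) ,
\end{align}
where $\tau$ runs over the labels, and $\lambda_\tau$ is an effective divisor that avoids $z_\sigma$ unless $\tau = \sigma$.

This decomposition need not be unique. Give each label the cost $\sum \tau_i^2$, perturbed very slightly so that the costs are linearly independent over $\mathbb{Q}$. Then every point has a unique cheapest decomposition. By strict convexity, the cheapest way to decompose a multiple of $(1,\tau)$ uses only $\tau$.

For each choice of the degrees $a_\tau = \deg \lambda_\tau$, the map (\ref{decomposition}) to the stratum is finite. We filter the stratum by the images, in order of increasing cost. Each resulting piece is universally homeomorphic to the open subset of $\prod \PP^{a_\tau}$ where the decomposition is the cheapest. It suffices to prove (\ref{goal}) on each piece.

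By Lemma \ref{defect}, we may assume that the piece meets the support at a point of defect less than $2c$. Since $\sum_{I'} d_i \leq AM$, at least $M/3$ of the ordinary roots there have light labels. Hence there is a light label $\tau$ with
\begin{align*}
a := a_\tau \geq \tfrac13 (2A+1)^{-4k} M .
\end{align*}
We fibre the piece by forgetting $\lambda_\tau$. Take a point of the base whose closure has dimension $e$, so that $e + a \leq M$. We must show that $R\Gamma_c$ of the fibre is $\leq M + 2 - c - 2e$. Again, Lemma \ref{defect} gives this unless the fibre meets the support at a point of defect less than $2c$, which we now assume.

On the fibre we have $\lambda = \lambda^0 + \lambda_\tau$ and $D = D^0 + \tau \lambda_\tau$, with $\lambda^0$ and $D^0$ fixed. Let $\LL$ be the space of those $\omega$ that vanish on $\lambda^0$. It has dimension $a+1$, and we identify it with the space of forms defining $\lambda_\tau$. Any part of a cheapest decomposition is cheapest. So the fibre is the open subset of $\LL \setminus 0$ defined by upper bounds for the multiplicities of $\lambda_\tau$ at points of $\lambda^0 \cup Z$. If $\tau \in \Sigma$, then there is no condition at $z_\tau$.

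Let $\cG$ be the restriction of $\cN[-e]$ to the fibre, extended by zero to $\LL \setminus 0$. It is monodromic, and $\cG \leq 0$. By Lemma \ref{mic}(iv), it suffices to prove that
\begin{align} \label{fibre goal}
R\Gamma(\LL \setminus 0, \cG) \leq a + 1 - c .
\end{align}

\emph{Step 2: Product structure.} The divisor $\sum \ve_i D_i$ is constant on $\LL \setminus 0$, so Lemma \ref{local}(b) applies there. We will use that lemma at points of size $O(cK)$, with some chosen groups and one further group $\beta$ that contains the remaining non-ordinary roots.

There is a polynomial $G$ of degree $O(cK)$, with roots near $\beta$ and depending only on the part of $\lambda_\tau$ near $\beta$, such that adding a multiple of $G$ changes neither that part nor $\eta_\beta$. Let $b = O(cK)$. If $c_0$ is small, then $\deg G + b \leq a$. So adding $GH$, with $\deg H < b$, defines a free local action of $\Aff^b$ on $\LL$.

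Suppose that the factors of the chosen groups are pulled back by $b$ functions that are coordinates on the orbit through our point. Suppose also that the open condition involves only $\beta$. Then $\cG$ is locally a direct sum of external products of those factors with complexes on the space of orbits.

\emph{Step 3: The case $\tau = \sigma \in \Sigma$.} We pass to $\cN^\sigma$, using Lemma \ref{support}(iii). Now $D$ is constant on the fibre, and $z = z_\sigma$ has type $\emptyset$. The multiplicity $w$ of $\sum D_i$ at $z$ is $O(cK)$. Let $\Delta \subset \LL \setminus 0$ be the locus where $\ord_z \lambda \geq w+1$. It has codimension $h \leq w+1$.

The complement of $\Delta$ is covered by $h$ affine open sets, so its cohomology is $\leq h \leq a + 1 - c$. Also, $i_\Delta^! \cG \leq h$. So it suffices to show that $i_\Delta^! \cG$ is supported in codimension at least $c$ in $\Delta$.

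Outside a closed set of that codimension, fewer than $2c$ of the roots of $\lambda_\tau - hz$, counted with multiplicity, are repeated or lie in $\lambda^0 \cup Z$. Such a point has size $O(cK)$. We choose the single group $\alpha = \{z\}$. Up to a linear change, $\eta_\alpha$ consists of the first $w+1$ Laurent coefficients of $\omega$ at $z$.

We may enlarge $\LL$ by dropping the vanishing condition at $z$, because that condition is already forced by (\ref{inequalities}). Then Step 2 applies with $b = w+1$, and $\Delta$ is the locus $\eta_\alpha = 0$.

The factor of $\alpha$ is monodromic in $\eta_\alpha$. By Lemma \ref{phase}, applied to the graph of $g_\alpha$, and by Lemma \ref{mic}(ii) and (iv), its costalk at $\eta_\alpha = 0$ is a shift of the stalk of $\cF_\alpha$. That stalk contains the factor $\cW^\emptyset$ at $z$. This vanishes if some $D_i$ contains $z$, and otherwise it vanishes because $\rho(z) \neq u_z$. Hence $i_\Delta^! \cG = 0$ near our point, and (\ref{fibre goal}) follows.

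\emph{Step 4: The case $\tau \notin \Sigma$.} Let $a' = \lfloor a/2 \rfloor$. The cover
\begin{align*}
\Sym^{a'}(\PP^2) \times \PP^{a-2a'} \longrightarrow \PP^a
\end{align*}
arranges the roots of $\lambda_\tau$ in pairs. Its degree $a!/(2^{a'} a'!)$ is odd. By transfer, it suffices to prove (\ref{fibre goal}) after pulling back $\LL \setminus 0$ and $\cG$ to this cover.

Call a pair \emph{degenerate} if its two points coincide. The degenerate pairs form a conic in $\PP^2$, whose complement is affine. Let $\Delta_h$ be the locus with at least $h$ degenerate pairs, and let $i_h$ be the inclusion of $\Delta_h^\circ := \Delta_h \setminus \Delta_{h+1}$. The inclusion of $\Delta_h^\circ$ in $\Delta_h$ is affine. Hence $i_{\Delta_h}^! \cG \leq h$.

Moreover, up to universal homeomorphism, $\Delta_h^\circ$ is affine over a projective variety of dimension at most $h+1$. So the strata with $h < 4c$ contribute only to degrees at most $8c \leq a+1-c$. As $\Delta_{4c}$ has dimension $a + 1 - 4c$, it now suffices to prove that
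\begin{align} \label{gain}
i_{\Delta_{4c}}^! \cG \leq 3c \quad \text{outside a closed set of codimension $c$ in $\Delta_{4c}$.}
\end{align}

A point of $\Delta_{4c}$ is described by $a - 4c$ points of $\PP^1$. Outside a closed set of codimension $c$, fewer than $2c$ of these coincide with another or lie in $\lambda^0 \cup Z$. Such a point has size $O(cK)$ and at most $5c$ degenerate pairs. We can choose $2c$ degenerate pairs that are double roots of $\lambda$ outside $Z$. Each of these will be a group $\alpha = \{r\}$.

For such a group, $h_\alpha$ is a ratio of two monic polynomials of the same degree $w$, where $2 \leq w < p - 1$. By Newton's identities, we may take in (\ref{expansion})
\begin{align*}
g_{\alpha l} = \sum_i \ve_i \sum_{y \in D_i \text{ near } r} (y-r)^l \qquad (1 \leq l \leq w+1) ,
\end{align*}
with $\mathbf{e}_{\alpha l} = -(t-r)^{-l}/l$ at the given point. Then
\begin{align*}
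\eta_\alpha \cdot g_\alpha = \sum_i \ve_i \sum_{y} f(y), \qquad f(y) = \sum_l \eta_{\alpha l} (y-r)^l .
\end{align*}
At the given point, $f'$ is the Taylor polynomial of $\omega/\mathrm{d}t$, so it has a double zero at $r$. By the versality of the unfolding of $y^3$, a change of $y$ depending on $\eta_\alpha$ turns $f$ into $y^3/3 - s_\alpha y$ plus a constant. The constant cancels in the sum.

Along $\LL$ we have $g_\alpha = 0$. Differentiating (\ref{expansion}) there shows that $f'$ and $\omega/\mathrm{d}t$ agree at the points of the $D_i$ near $r$. So the critical points of $f$ near $r$ are the two roots of $\lambda_\tau$ there, and $s_\alpha$ is a unit times their discriminant. Since $2\tau_i < B$, the factor of $\alpha$ is therefore $s_\alpha^* \cG_\tau$.

Step 2 now applies with $b = 2c$, and it gives
\begin{align*}
\cG \cong \cG_\tau^{\boxtimes 2c} \boxtimes \cG' .
\end{align*}
Locally, the cover and the conditions for the other pairs to be degenerate involve only the roots near $\beta$. So they respect this product. As $\cG \leq 0$ and $\cG_\tau$ is generically non-zero in degree $-1$, we have $\cG' \leq 0$.

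Let $h \geq 4c$. On any local component of $\Delta_h^\circ$, at most $3c$ of the degenerate pairs are not among those chosen. Each of these raises the perverse degree of $i_h^! \cG$ by at most one. By Lemma \ref{airy}, the chosen pairs do not raise it at all. Hence $i_h^! \cG \leq 3c$. Finally, $i_{\Delta_{4c}}^! \cG$ is a successive extension of the direct images of the $i_h^! \cG$ under affine maps. This proves (\ref{gain}).
\end{proof}

We can now remove the restriction (\ref{truncated}).

\begin{proof}[Proof of Proposition \ref{key}]
Fix a small $c_0$ as in Proposition \ref{vanishing}, and then fix a power of two $B \geq 16A/c_0$. It is important here that $c_0$ does not depend on $B$. We assume that $p > 4kB^B$ and that $n$ is large. Let $\sF_i = \Gamma^{d_i}$ for $i \in I'$, and let $\overline{\eta}$ be a geometric generic point of $T$ specialising to $u$. We claim that
\begin{align} \label{cone}
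\operatorname{Cone} \big( \cK_u \to \cK_{\overline{\eta}} \big) \leq -c_1 n , \qquad c_1 := \frac{c_0}{3B^B} .
\end{align}

Filter the symmetric algebra by the powers of the ideal generated by the $B$-th powers of linear forms. Iterating and dualising, we obtain a filtration of $\Gamma^{d_i}$ with quotients
\begin{align*}
\bigotimes_{r \geq 0} \big( \overline{\Gamma}{}^{m_{ir}} \big)^{(B^r)} , \qquad \sum_r B^r m_{ir} = d_i .
\end{align*}
It suffices to prove (\ref{cone}) when each $\sF_i$ is one of these quotients. By the pigeonhole principle, there is $1 \leq r_0 \leq B$ with $B^{r_0} \sum_i m_{ir_0} \leq An/B$. Put $K = B^{r_0}$ and $c = \lfloor c_0 n/K \rfloor$. Then
\begin{align*}
\nu := \sum_i \sum_{r \geq r_0} m_{ir} \leq \frac{2An}{BK} \leq \frac{c}{4} .
\end{align*}

Let $\cK_0$ be the complex formed from the factors with $r < r_0$, which have the form (\ref{truncated}). By Lemma \ref{functors}(ii), the sheaf of a $B^r$-th twist is supported on multiples of $B^r$. So the other factors give a complex $\mathcal{Z} \leq 0$ supported on tuples of divisors with at most $\nu$ distinct points in all. We restrict $\mathcal{Z}$ to the divisors that avoid $Z$, and we map these to $T$ by their rational function $\rho_1$. Then $\cK$ is the convolution with proper supports $\cK_0 * \mathcal{Z}$.

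We check that Proposition \ref{vanishing} applies to $\cK_0$ at each point $u/\rho_1$. At a point of the support with defect less than $2c$, the function $\rho$ has degree $O(cK)$, and it equals $u/\rho_1$ at all but $2c$ finite points of $Z$. So there is at most one such function $\rho$. If it exists, then $\rho\rho_1$ has at most $2c + \nu$ distinct finite zeros and poles, and it is constant on at least $n - 2c$ roots of $Q$. Hence $\rho\rho_1$ is exceptional. By the hypothesis on $u$, for each $\sigma$ there is a point $z_\sigma$ of type $\sigma$ at which $\rho \neq u/\rho_1$.

Therefore $\cK_0' * \mathcal{Z}$ has stalk $\leq 1 - c + 2\nu \leq 1 - c/2$ at $u$. Its generic stalk is $\leq \nu - M - 1$. The complex $\cU_0 * \mathcal{Z}$ is built from constant sheaves, so it does not contribute to the cone. This proves (\ref{cone}).

By Nakayama's lemma, (\ref{cone}) also holds for the lift of $\cK$ to characteristic zero, with which we work from now on. In the notation of Lemma \ref{lisse}, it follows that
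\begin{align*}
\cK'_u \leq 1 - c_1 n, \qquad R\Gamma_c(T,\cK') \leq M+1 .
\end{align*}
The triangle is defined over $\Fq$, the complex $\cK'$ has weight at most $d$ \cite{Del, BBD}, and the trace function of $\cU$ is constant. Also, $|T(\Fq)| \geq (q/2)^{M+1}$. By the trace formula, our coefficient of $\Xi(u) - \overline{\Xi}$ is at most
\begin{align} \label{trace bound}
q^{\frac{1 - c_1 n}{2}} \dim H^*(\cK'_u) + C^n q^{-\frac{M+1}{2}} \dim H_c^*(T,\cK') .
\end{align}

It remains to show that these dimensions are at most $C^n$. The total rank of $\cU$ is at most $\dim H^*(\cK_{\overline{\eta}})$. So it suffices to treat the stalks of $\cK$ and $H_c^*(T,\cK)$. Each of these is the compactly supported cohomology of a variety whose coordinates are the coefficients of the $F_i$ and $H_i$, the variables $y_{iz}$, and possibly $u$.

We express that $H_i$ is square-free by a B\'ezout identity between $H_i$ and $H_i'$. This idea is due to Sawin and Shusterman, and we learned it from \cite{GWX}. The variety is then defined by $O(n)$ equations of bounded degree in $O(n)$ variables. The sheaf is a sign local system tensored with $\cL_\psi(g)$, where
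\begin{align*}
g = \sum_z \sum_{i \in \sigma(z)} \ve_i F_i(z) y_{iz}.
\end{align*}
Scaling all of these $y_{iz}$ together preserves the variety. So the locus $g \neq 0$ is the product of $\Gm$ with the locus $g = 1$, and it suffices to apply Lemma \ref{betti} to $g = 0$ and to $g = 1$. The proposition now follows from (\ref{trace bound}), with $\delta_0 = c_1/2$.
\end{proof}

\section{Ratios}

We now solve the recurrence of Section \ref{reduction section}.

\begin{proof}[Proof of Theorem \ref{ratios theorem}]
Throughout, we consider only terms of degree at most $An$ in $Y$, and $\approx$ denotes equality up to $q^{-j/2+o(n)}$. Put
\begin{align*}
U_i^\sigma := \prod_{\sigma' \neq \sigma} (\nabla - X_{\sigma'}^j) \, S_i , \qquad \Pi_\sigma := \prod_{\sigma' \neq \sigma} (X_\sigma^j - X_{\sigma'}^j) .
\end{align*}
By Lagrange interpolation,
\begin{align} \label{lagrange}
S_0 = \sum_{\sigma \in \Sigma} \frac{U_0^\sigma}{\Pi_\sigma} .
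\end{align}
Proposition \ref{recurrence} gives $U_{i+1}^\sigma \approx X_\sigma^j U_i^\sigma$. Hence
\begin{align*}
X_\sigma^{-N} U_0^\sigma \approx X_\sigma^{-N-\ell j} U_\ell^\sigma .
\end{align*}
The functional equation gives $S_i(X,Y) = X_\sigma^{N+ij} S_i(X^\sigma,Y)$. For $i \geq \ell$, Lemma \ref{diagonal} lets us replace $S_i$ by $\cD$ in all terms of degree at most $4n$ in each variable $X_1, \ldots, X_{2k}$.

Let $G_\sigma := \prod_{i \leq k < i'} (1 - X_i^\sigma X_{i'}^\sigma)$. Since $|\Sigma| j \leq n/2$, it follows that
\begin{align} \label{one term}
G_\sigma X_\sigma^{-N} U_0^\sigma \approx \Pi_\sigma G_\sigma \cD(X^\sigma,Y)
\end{align}
for each coefficient whose exponents in $X$ all lie in $[-3n,3n]$. The left side has no other terms. By Lemma \ref{main term}, the coefficients of $G_\sigma \cD(X^\sigma,Y)$ of degree $m$ in $X^\sigma$ are at most $C^n q^{-m/5}$. So the other terms on the right side are negligible, and (\ref{one term}) holds pointwise for $\frac12 \leq |X_i| \leq 2$.

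Let $H := \prod_\sigma \Pi_\sigma G_\sigma$. By (\ref{lagrange}) and (\ref{one term}), we have $H \cdot (S_0 - \cT) \approx 0$ in the same region. On each of the tori $|X_i| = 2^{\pm 3^{-i}}$, every factor of $H$ is a difference of two monomials, and the ratio of their absolute values is bounded away from $1$. So $|H| \geq C^{-n}$ there.

By Lemma \ref{main term} and the maximum principle, we obtain $S_0 \approx \cT$ whenever $2^{-3^{-i}} \leq |X_i| \leq 2^{3^{-i}}$ for all $i$. Finally, $S_0 = (1 + O(q^{1-n})) \langle \cR \rangle$. Since $j \gg n$, the theorem follows.
\end{proof}

\section{Zeros, Primes, and Moments of Derivatives}

For $I_0 \subseteq I$, let $\partial$ be the operator that applies $\prod_{i \in I_0} (-X_i \frac{\partial}{\partial X_i})$ and then sets $X = Y$. Then
\begin{align*}
\partial \cR = \prod_{i \in I_0} \sum_{m_i \geq 1} \tr \big( \Theta_\chi^{\ve_i m_i} \big) Y_i^{m_i} .
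\end{align*}

\begin{lemma} \label{traces}
If $p$ is sufficiently large in terms of $k$ and $A$, then the coefficients of $\partial (\langle \cR \rangle - \cT)$ of total degree at most $An$ are exponentially small in $n$.
\end{lemma}

\begin{proof}
We apply Theorem \ref{ratios theorem} with $A+1$ in place of $A$. The terms that it does not cover are terms of $\cT$ whose degree in $Y$ is some $m > (A+1)n$. In these, the negative exponents of $X$ have a sum $-\nu$ with $\nu \geq m - An > n$. By Lemma \ref{main term}, their coefficients are at most $n^C 4^{-\nu} e^{2m/n}$.
\end{proof}

\begin{lemma} \label{arithmetic factor}
If $|Y_i| = e^{-i/N}$ and $|X_i - Y_i| \leq \frac{1}{10N}$ for all $i \in I$, then $\cT - \cT_0 \ll 1/N$.
\end{lemma}

\begin{proof}
Put $d(a,b) = |Y_a^{\ve_a} - Y_b^{\ve_b}|$, which is $\gg 1/N$ for $a \neq b$. Let $\sigma_+$ and $\sigma_-$ be the two halves of $\sigma$. In $\cD_0(X^\sigma,Y)$, the factors that involve an index outside $\sigma$ cancel up to constants. This leaves
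\begin{align*}
\cD_0(X^\sigma,Y) \ll N^{-|\sigma|} \, \frac{\prod_{a < a' \in \sigma_+} d(a,a')^2 \prod_{b < b' \in \sigma_-} d(b,b')^2}{\prod_{a \in \sigma_+, \, b \in \sigma_-} d(a,b)^2} .
\end{align*}
If $(a,b) \in \sigma_+ \times \sigma_-$ is a closest pair, then $d(a,a') \leq 2d(a',b)$ and $d(b,b') \leq 2d(a,b')$. By removing such pairs one at a time, we obtain a matching of $\sigma_+$ with $\sigma_-$ for which
\begin{align*}
\cD_0(X^\sigma,Y) \ll \prod_{(a,b)} \big( N d(a,b) \big)^{-2} .
\end{align*}
Since $\cA(Y,Y) = 1$, we also have $\cA(X^\sigma,Y) - 1 \ll 1/N + \sum_{(a,b)} d(a,b)$. The product of these two bounds is $O(1/N)$, and $|X_\sigma^N| \leq 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeros theorem}]
The corresponding average over $U(N)$ is independent of $y$, and it has the stated limit by Dyson's formula for the correlation functions. So we need only compare the two averages. By inclusion and exclusion, which increases $A$ by a factor of at most $r$, we may drop the condition that the indices are distinct. By Poisson summation, the sum over zeros is then
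\begin{align*}
N^{-r} \sum_{m \in \mathbb{Z}^r} \widehat{f} \Big( \frac{m}{N} \Big) \prod_{a=1}^r e^{-2\pi i m_a y/N} \tr \Theta_\chi^{m_a} .
\end{align*}

Fix which of the $m_a$ are positive, negative, and zero. Each zero entry contributes a factor $N$. Suppose that $r' \geq 1$ entries are non-zero. Take $k = r$, and choose $I_0$ of size $r'$ to match their signs. By Lemma \ref{traces}, the difference between the two averages is, up to a negligible error, the integral of $\partial(\cT - \cT_0)$ against a kernel on the torus of Lemma \ref{arithmetic factor}.

By that lemma and Cauchy's inequality, $\partial(\cT - \cT_0) \ll N^{r'-1}$. By partial summation, the kernel is $O_f \big( \prod_{i \in I_0} (1 + N|\theta_i|)^{-1} \big)$ in suitably centred angles $\theta_i$. So its $L^1$-norm is $O_f \big( (N^{-1} \log N)^{r'} \big)$. Hence the difference is $O_f \big( N^{-1} (\log N)^r \big)$.
\end{proof}

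\begin{proof}[Proof of Theorem \ref{primes theorem}]
Take $k = 1$ and $I_0 = I$, and put $w = Y_1Y_2$. By Lemma \ref{traces}, $\langle |\tr \Theta_\chi^m|^2 \rangle$ is, up to $O(1)$, the coefficient of $w^m$ in $\partial \cT$. The term $\sigma = \emptyset$ contributes
\begin{align*}
q^{-m} \sum_{\deg F = m} \Lambda(F)^2 + O(1) = m + O(1).
\end{align*}
The term $\sigma = I$ of $\partial \cT$ is
\begin{align*}
- \frac{w^{N+1}}{(1-w)^2} \, \cA \big( (Y_2^{-1},Y_1^{-1}), Y \big) .
\end{align*}
The last factor equals $1$ when $w = 1$. Let $\sum a_l w^l$ be the part of its Laurent series that involves only $w$. Then $\sum a_l = 1$, and $a_l \ll 2^{-|l|}$ by Lemma \ref{main term}. So this term contributes
\begin{align*}
- \sum_l a_l \max(m - N - l, 0) = -\max(m-N,0) + O(1).
\end{align*}
Hence $\langle |\tr \Theta_\chi^m|^2 \rangle = \min(m,n) + O(1)$ for every $\vartheta$.

For non-trivial $\chi$ we have $\sum_{\deg F = m} \Lambda(F)\chi(F) = -q^{m/2} \tr \Theta_\chi^m + O(1)$. For the trivial character, the sum is $q^m - n\mathbf{1}_{n \mid m}$. The theorem follows by Parseval's identity.
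\end{proof}

\begin{proof}[Proof of Corollary \ref{moments corollary}]
In Theorem \ref{ratios theorem} we take $Y = 0$ and $X_i = e^{-\alpha_i/N}$, with $|\alpha_i| = i$. Each $X_\sigma^N \cD_0(X^\sigma,0)$ is $O(N^{k^2})$, and $\cA(X^\sigma,0)/e_\infty = a_k + O(1/N)$. Therefore
\begin{align*}
\bigg\langle \prod_{i \in I} L \Big( \frac12 + \frac{\alpha_i}{N \log q}, \chi^{\ve_i} \Big) \bigg\rangle = a_k \cT_0(X,0) + O \big( N^{k^2-1} \big) .
\end{align*}
We differentiate at $\alpha = 0$ by Cauchy's formula, recall that $\cT_0$ is the average over $U(N)$, and average over $\vartheta$.
\end{proof}

\end{document}
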